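\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}

\title{Translation Invariance of the Gibbs Measures of the Heisenberg and Spin $O(n)$ Models in $d=3$ at Low Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

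\begin{document}
\maketitle

\begin{abstract}
We prove that, for $n\ge3$ and at sufficiently low temperature, every Gibbs measure of the nearest-neighbour spin $O(n)$ model on $\Z^3$ is translation invariant, and that the extremal Gibbs measures are the rotations of a single magnetised state. This is an analogue of the Aizenman--Higuchi theorem for the classical Heisenberg model in three dimensions. The proof uses a block-spin renormalisation group (RG) whose estimates hold for all boundary conditions. It shows that the block magnetisation satisfies the reverse H\"older inequality known for minimising harmonic maps, so that its defects can be avoided by a closed surface.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge3$, let $\Sp$ be the unit sphere of $\R^n$ with its uniform probability measure, and let $\Lambda_N=[-N,N]^3\cap\Z^3$. A configuration is a function $\sigma:\Z^3\to\Sp$.

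\begin{definition}
Given $\beta>0$, a finite set $\Lambda\subset\Z^3$ and a configuration $\tau$, the spin $O(n)$ model with boundary condition $\tau$ is the probability measure
\begin{equation}
\mu_\Lambda^\tau(d\sigma)\propto\exp\Big(-\frac\beta2\sum_{\{x,y\}\cap\Lambda\ne\emptyset}|\sigma_x-\sigma_y|^2\Big)\prod_{x\in\Lambda}d\sigma_x ,
\end{equation}
where the sum is over nearest-neighbour bonds and $\sigma=\tau$ off $\Lambda$. A \emph{Gibbs measure} is a probability measure on configurations whose conditional laws in finite sets are the $\mu_\Lambda^\tau$. The set of Gibbs measures is denoted $\cG_\beta$.
\end{definition}

The case $n=3$ is the classical Heisenberg model. Fr\"ohlich, Simon and Spencer \cite{FSS} proved long-range order for large $\beta$, so that $\cG_\beta$ contains a sphere of magnetised states. We determine whether it contains anything other than their mixtures.

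\subsection{Addressed problems}

For discrete spins, the answer depends on whether interfaces are rigid. All Gibbs measures of the planar Ising model are translation invariant, by the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}, while Dobrushin \cite{Dob} showed that this fails in three dimensions. A continuous symmetry makes the surface tension vanish \cite{FP}. However, boundary conditions can still force defects into the system, such as the hedgehog $x/|x|$ for $n=3$, and the lattice could conceivably pin them.

\begin{problem}\label{prob1}
Is every element of $\cG_\beta$ translation invariant when $\beta$ is large?
\end{problem}

\begin{problem}\label{prob2}
Find all extremal elements of $\cG_\beta$ when $\beta$ is large.
\end{problem}

To our knowledge, both problems were open for every $n\ge3$. Our main result solves them.

\begin{theorem}\label{thm:main}
For each $n\ge3$ there is $\beta_0<\infty$ such that the following hold for $\beta\ge\beta_0$.
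\begin{enumerate}
\item[(i)] For all $N\ge1$, all $\tau$ and every unit vector $v\in\Z^3$, the laws of $(\sigma_x)_{|x|\le N^{9/10}}$ and $(\sigma_{x+v})_{|x|\le N^{9/10}}$ under $\mu_{\Lambda_N}^\tau$ are within total variation distance $C_{n,\beta}N^{-2/5}$. In particular, every Gibbs measure is translation invariant.
\item[(ii)] The extremal Gibbs measures form a single $O(n)$-orbit $\{\mu_e:e\in\Sp\}$, with $\mu_e(\sigma_0)=m_*e$ for some $m_*>0$. Every Gibbs measure equals $\int\mu_e\,\lambda(de)$ for a probability measure $\lambda$ on $\Sp$.
\end{enumerate}
\end{theorem}

\begin{remark}
The assumption $n\ge3$ is used in Lemma~\ref{lem:collar}, Proposition~\ref{prop:cacc} and Section~\ref{sec:upper}. We make no claim for $n=2$, where vortex lines cannot be avoided by surfaces, or for $d\ge4$.
\end{remark}

\subsection{Block structure and fluctuation integral}

For small exponents $\kappa,\gamma,b$ chosen in Section~\ref{sec:param}, let
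\begin{equation}
\ell_0=\beta,\quad M_k=\lceil\ell_k^\gamma\rceil,\quad \ell_{k+1}=M_k\ell_k,\quad
\delta_k=\ell_k^{-\kappa},\quad \Theta_k=\delta_k^{-1/10},\quad w_k=\ell_k\lceil\ell_k^b\rceil .
\end{equation}
A \emph{$k$-block} is a cube of the grid $\ell_k\Z^3$. We rescale space so that the spins sit on the $0$-blocks. Besides $\R^3$, we allow any coordinate to be periodic, with a period that is an even multiple of $\ell_k$ and at least $100w_k$.

A \emph{$k$-field} is an $\R^n$-valued function of $k$-blocks, taking values in $\Sp$ if $k=0$. We write $\nabla$ for differences between adjacent blocks, $\|\cdot\|$ for the $\ell^2$-norm with counting measure, and $Q_k$ for averaging over $k$-blocks. In spatial integrals, fields are step functions. Distances are in the sup norm, $X^{+t}$ is the $t$-neighbourhood of $X$, and $D_t$ is a cube of half-side $t$.

Let $D$ be a finite union of $k$-blocks, $k\ge1$. A \emph{$k$-system} on $D$ with field $\psi$ is the probability measure on the spins in $D$ with partition function
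\begin{equation}\label{eq:W}
e^{-W_k(\psi)}=\int\exp\Big(-\frac{\ell_0}2\|\nabla\sigma\|^2-\frac{\ell_k}2\|\psi-Q_k\sigma\|^2\Big)F(\sigma)\,d\sigma .
\end{equation}
Here $F$ is any positive continuous function of the spins adjacent to $\partial D$. The system is \emph{free} if $F=1$. The restriction of a system to a smaller set is again a system. We call $W_k$ the \emph{effective potential}, and note that
\begin{equation}\label{eq:force}
\partial_yW_k=\ell_k\big(\psi_y-\langle Q_k\sigma(y)\rangle\big).
\end{equation}
For $k=0$ we put $\sigma=\psi$ and $W_0=\frac{\ell_0}2\|\nabla\psi\|^2-\log F$. Gaussian convolution gives the fluctuation integral
\begin{equation}\label{eq:RG}
e^{-W_k(\psi)}=\mathrm{const}\int\exp\Big(-W_i(\phi)-\frac{a_{ik}}2\|\psi-Q_k\phi\|^2\Big)d\phi,\qquad i<k,
\end{equation}
over $i$-fields $\phi$, where $a_{0k}=\ell_k$ and $a_{ik}=(\ell_k^{-1}-\ell_i^2\ell_k^{-3})^{-1}\in[\ell_k,2\ell_k]$ for $i\ge1$. Thus we may adjoin a random $i$-field $\phi$ to any $k$-system. Given $\phi$, the spins form an $i$-system. Given the spins, $\phi$ is independent in different $k$-blocks.

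\subsection{Overview of the proof}

Section~\ref{sec:eff} states three properties of a level $k$. First, a nearly constant field screens the spins from everything far away. Second, $W_k$ is nearly quadratic at such fields. Third, $W_k$ is comparable to a Dirichlet energy for all fields, with constants independent of $k$.

Section~\ref{sec:stab} deduces a Caccioppoli inequality, and uses it to show that the integral \eqref{eq:RG} is concentrated near a linear solution for any boundary condition. With this, Sections~\ref{sec:I}--\ref{sec:III} carry the three properties to level $k+1$.

In Section~\ref{sec:main}, Gehring's lemma improves the Caccioppoli inequality to a bound on the number of defects. This gives a screening surface around the origin. The noisy block averages of a configuration and of its translate have almost the same law, so the two can be coupled to agree on this surface, and hence inside it.

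\subsection{Relation to earlier works}

\noindent(1) For the XY model, Fr\"ohlich and Pfister \cite{FP} classified the periodic Gibbs measures at all but countably many temperatures, and discussed whether vortices can break translation invariance. Their classification uses correlation inequalities, which we do not need. The Aizenman--Higuchi theorem was extended to planar Potts models in \cite{CDIV}.

\medskip\noindent(2) Rigorous block-spin analysis of massless models goes back to Gaw\k{e}dzki and Kupiainen \cite{GK}. The transformation \eqref{eq:RG} and the expansion around a background field are those of Balaban's low-temperature analysis of the $O(n)$ model \cite{Bal1,Bal2}. We do not use his results, since we need estimates for arbitrary boundary conditions. In place of cluster expansions, we use couplings of block updates, in the spirit of \cite{DS}, and reflection positivity \cite{FSS,FILS}.

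\medskip\noindent(3) The variational arguments come from the regularity theory of harmonic maps \cite{SU}. In particular, the projection from a generic point and the route to higher integrability are due to Hardt, Kinderlehrer and Lin \cite{HKL}, and hole-filling is due to Widman \cite{Wid}. Garban and de Montgolfier \cite{GdM} recently developed a regularity theory for lattice harmonic maps and applied it to low-temperature Gibbs measures of the $O(n)$ model. Here these ideas are applied to the effective potentials at all scales, with $\beta$ fixed.

\subsection{Notation and choice of parameters}\label{sec:param}

Constants $c,C$ depend only on $n$. We write $\hat v=v/|v|$, with $\hat0$ an arbitrary unit vector. Given $e\in\Sp$, $v^\parallel=v\cdot e$ and $v^\perp=v-v^\parallel e$. Derivatives are measured as multilinear maps with respect to the sup norm.

\begin{itemize}
\item At level $k$ we drop the label $k$ and replace $k+1$ by $+$. We set $L=\ell_+$, $a=a_{k,k+1}$ and $r=L\lceil L^{b/2}\rceil$.
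\item Let $\alpha=1/100$. We let $j$ be the largest level with $\ell_j\le\ell^{1-\alpha}$, or $j=0$ if there is none.
\item $K$ denotes a quantity $\ell^{C\gamma}$, where $C$ may change from line to line.
\item We first choose $\kappa\le\alpha/100$ as required in Section~\ref{sec:main}, then $\gamma$, then $b$, and finally $\beta_0$. The choices ensure that all the factors $K$ and $\ell^{Cb}$ below satisfy
\begin{equation}\label{eq:hier}
K\le\delta^{-\alpha/100},\qquad \ell^{Cb}\le M^{\kappa/100}.
\end{equation}
\item A quantity is \emph{negligible} if it is $O(\exp(-c\ell^{b/5}))$.
\end{itemize}

Two elementary facts are used repeatedly. First, the derivatives of effective potentials and of expectations are cumulants, so each is bounded by a power of $\ell$. If a difference of such functions is negligible on a sup-norm ball of radius $\delta_+$, then its derivatives of fixed order are negligible there, by the Landau--Kolmogorov interpolation inequality.

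Second, let $S$ be a function of at most $\ell^{1/10}$ variables in $\R^n$ or $\Sp$. Suppose it is the sum of an $\ell^C$-Lipschitz function and a quadratic form in the Euclidean variables with spectrum in $[\ell^{-C},\ell^C]$. Comparing volumes shows that, under the probability density proportional to $e^{-S}$,
\begin{equation}\label{eq:nearmin}
\mathbb P\big(S>\min S+\ell^{3/5}\big)\le e^{-\sqrt\ell}.
\end{equation}

\section{Effective potentials}\label{sec:eff}

\subsection{Controlled levels}

Each level will have a preferred field length $m=m_k$, with $m_0=1$. For a $k$-field $\psi$, define
\begin{equation}
\varrho_y=|\psi_y|-m,\qquad \cE_k(\psi;D)=\ell\big(\|\nabla\psi\|^2+\|\varrho\|^2\big),\qquad s_z=\max_{y\subset z^{+2w}}|\psi_y-m\hat\psi_z| ,
\end{equation}
where the norms are taken over $D$. Then $\ell s_z^2\le\ell^{Cb}\cE_k(\psi;z^{+2w})$. We say that $\psi$ is \emph{cold} at the block $z$ if $z^{+2w}\subset D$ and $|\psi-me|\le\delta$ on $z^{+2w}$ for some $e\in\Sp$.

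Let $G_z(\psi)=\partial_zW_k(\psi)$ for the free system on $z^{+2w}$. Let $\cH_k^0$ be the Gaussian effective form,
\begin{equation}
(\psi,\cH^0_k\psi)=\inf_u\big\{\ell_0\|\nabla u\|^2+\ell\|\psi-Q_ku\|^2\big\},\qquad \cH_0^0=\ell_0\nabla^*\nabla ,
\end{equation}
where $u$ is unconstrained. It lies between $c\ell\nabla^*\nabla$ and $C\ell\nabla^*\nabla$. The upper bound follows by trilinear interpolation, and the lower bound from the Cauchy--Schwarz estimate
\begin{equation}\label{eq:CS}
\ell\|\nabla Q_ku\|^2\le\ell_0\|\nabla u\|^2 .
\end{equation}
Finally, on a torus with $N_k$ blocks, let $V_k$ be $W_k$ plus the constant that makes $e^{-V_k}$ a probability density.

\begin{definition}\label{def:control}
Level $k\ge1$ is \emph{controlled} if the following hold for some $m_k$ with $|m_k-m_{k-1}|\le\ell_{k-1}^{-1/2}$.
\begin{enumerate}
\item[(M)] (Mixing) For each $D$ there are Markov kernels $P_\psi$ which fix the spins adjacent to $\partial D$ and preserve every system on $D$ with field $\psi$. For any $(\psi,\sigma)$ and $(\psi',\sigma')$, there is a coupling of $P_\psi(\sigma,\cdot)$ and $P_{\psi'}(\sigma',\cdot)$ such that, for every block $z$:
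\begin{enumerate}
\item[(a)] if $(\psi,\sigma)=(\psi',\sigma')$ on $z^{+w}\cap D$, the outputs agree on $z$;
\item[(b)] if $\psi$ is cold at $z$ and $\psi'=\psi$ on $z^{+2w}$, the outputs agree on $z$ with probability at least $1-\exp(-\ell^{b/4})$.
\end{enumerate}
\item[(S)] (Small fields) $G_z(me)=0$, and $\|D^2G_z\|\le\ell\Theta$ at fields that are cold at $z$. The derivative $DG(me)$ acts as a convolution $\cH=\cH_k$ on $\psi^\perp$ and a convolution $\cM$ on $\psi^\parallel$, where
\begin{equation}
e^{-\eta_k}\cH_k^0\le\cH\le e^{\eta_k}\cH_k^0,\qquad \eta_k=\sum_{i<k}\delta_i^{1/2},\qquad \|\cM-\ell\|_{\infty\to\infty}\le\ell/2 .
\end{equation}
\item[(L)] (Large fields) On every torus, $V_k(me)\le N_k$, and for all $\psi$,
\begin{equation}\label{eq:L}
c_0\cE_k(\psi)-\sqrt\ell N_k\le V_k(\psi)\le C_0\cE_k(\psi)+\sqrt\ell N_k .
\end{equation}
\end{enumerate}
\end{definition}

The form of $DG(me)$ in (S) is forced by symmetry. Lattice reflections show that both kernels are even. Rotating $e$ in the identity $G_z(me)=0$ gives $\cH1=0$.

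Level $0$ is also regarded as controlled. There (M) holds with the identity kernel, (L) is immediate, and $G=\cH\psi$ with $\cH=\cH_0^0$. There is no longitudinal variable, and we use $\psi^\perp$ as a coordinate near $e$.

\begin{theorem}\label{thm:RG}
There are $c_0,C_0$ depending only on $n$ such that all levels are controlled when $\beta\ge\beta_0$.
\end{theorem}

Until the end of Section~\ref{sec:III}, we assume that the levels up to $k$ are controlled.

\subsection{Screening}

\begin{lemma}\label{lem:screen}
The following hold at a controlled level.
\begin{enumerate}
\item[(i)] Two systems on $D$ with the same field can be coupled so that, at each cold block $z$, they disagree with negligible probability. In particular, $\partial_zW_k-G_z$ is negligible at fields that are cold at $z$.
\item[(ii)] If $s_z\le\delta$, then for some scalar $\lambda_z$,
\begin{equation}\label{eq:expand}
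G_z(\psi)=m(\cH\hat\psi)_z+\lambda_z\hat\psi_z+O(K\ell\Theta s_z^2).
\end{equation}
\item[(iii)] Let a surface $\Sigma$, made of $|\Sigma|$ block faces, separate an inside from an outside. Join one of two inside Hamiltonians to one of two outside Hamiltonians by the usual bonds across $\Sigma$, and let $e^{-W^{ii'}}$, $i,i'\in\{1,2\}$, be the partition functions. Suppose that on $\Sigma^{+2w+\ell}$ all four measures are systems with the same field, cold at the blocks touching $\Sigma$. Then $|\Sigma|^{-1}(W^{11}-W^{21}-W^{12}+W^{22})$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply (M) to samples of the two systems and use \eqref{eq:force}. For (ii), expand at the constant field $me$ with $e=\hat\psi_z$, and note that $\psi^\perp=m\hat\psi^\perp+O(s_z^2)$.

For (iii), let $f_i$ be the logarithm of the $i$th inside partition function, as a function of the outside spins. By Jensen's inequality, $W^{1i'}-W^{2i'}$ lies between the expectations of $f_2-f_1$ in the measures $(1,i')$ and $(2,i')$. Changing one spin changes $f_i$ by at most $C\ell_0$. By (i), the four expectations therefore agree up to a negligible multiple of $|\Sigma|$.
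\end{proof}

\subsection{The linear problem}

For $i\in\{j,k\}$ and real functions $u,v,x$ of $i$-blocks, $k$-blocks and $(k+1)$-blocks of $\R^3$, let
\begin{equation}\label{eq:q}
q_i(u,v;x)=(u,\cH_iu)+a_{ik}\|v-Q_ku\|^2+a\|x-Q_+v\|^2 .
\end{equation}
If $i=k$, we put $v=u$ and omit the middle term. Let $\cA_i$ be the matrix of $q_i(\cdot,\cdot;0)$. The next lemma is proved in Appendix~\ref{app:lin}.

\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item[(i)] We have $\cA_k\ge\ell/K$. If $f$ is $L^{-1-b/4}$-Lipschitz, then $(e^fX,\cA_ie^{-f}X)\ge\frac12(X,\cA_iX)$ for finitely supported $X$.
\item[(ii)] The minimiser of $q_i$ has $v=\Gamma_ix$, where $\Gamma_i1=1$ and
\[
\|\Gamma_ix\|_\infty+M\|\nabla\Gamma_ix\|_\infty\le\ell^{Cb}\|x\|_\infty .
\]
\item[(iii)] Impose $v=0$ on any set of $k$-blocks. The Green's function of $\cA_i$ with a unit source at one of the remaining coordinates $v_y$ is bounded by $K/\ell$.
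\end{enumerate}
The kernels in (ii) and (iii) are also bounded by $\ell^C\exp(-\dist/L^{1+b/4})$.
\end{lemma}

\section{Stability analysis}\label{sec:stab}

\subsection{A Caccioppoli inequality}

To apply Lemma~\ref{lem:screen}(iii) to an arbitrary field, we first make the field cold on a surface.

\begin{lemma}\label{lem:collar}
Let $k\ge1$ and $\rho=\ell\delta^{-2}$, and let $\Sigma$ be the boundary of a cube of blocks. Any $k$-field $\psi$ can be modified on $\Sigma^{+3w}$, in a way depending only on its values on $\Sigma^{+2\rho}$, so that it becomes cold at the blocks touching $\Sigma$. The modification changes any effective potential by at most $C\delta^{-10}\cE_k(\psi;\Sigma^{+2\rho})$.
\end{lemma}

\begin{proof}
Call a block quiet if $|\nabla\psi|,|\varrho|\le\delta^2$ within distance $\rho$ of it. On the centres of quiet blocks, $\hat\psi$ is $C/\rho$-Lipschitz. Extend it to a $C/\rho$-Lipschitz map $u:\R^3\to\R^n$.

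We move $u$ away from zero on $\Sigma$ by a colouring argument, as in \cite{Don}. Colour a grid of $\rho$-cubes periodically with $27$ colours. Give each cube a $C/\rho$-Lipschitz bump function $\chi$ equal to one on it, so that bumps of the same colour have disjoint supports. Let $\epsilon_1=1/100$ and $\epsilon_{i+1}=c\epsilon_i^n$. At stage $i$, for each cube $B$ of colour $i$, add $p\chi$ to the current map, with $|p|\le\epsilon_i$ chosen so that the result has norm at least $4\epsilon_{i+1}$ on $\Sigma\cap B$. This is possible because the $s$-neighbourhood of the image of $\Sigma\cap B$ has volume at most $Cs^{n-2}\le Cs$.

The total correction $h$ satisfies $|h|\le1/50$, and $|u+h|\ge c$ on $\Sigma$. Multiply $h$ by a cutoff that is one where $|u|\le1/4$ and zero where $|u|\ge1/2$, and add it to $u$. The resulting map $u'$ is $C/\rho$-Lipschitz, equals $\hat\psi$ at quiet blocks, and has $|u'|\ge c$ on $\Sigma^{+3w}$.

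Replace $\psi$ by $m\hat u'$ on the non-quiet blocks of $\Sigma^{+3w}$. The new field is cold, since $C\ell^b\delta^2\le\delta$. At most $C\delta^{-10}\cE_k(\psi;\Sigma^{+2\rho})/\ell$ blocks were changed, and by \eqref{eq:force} each change costs at most $C\ell(1+\varrho_y^2)$.
\end{proof}

\begin{proposition}\label{prop:cacc}
Let $D_s\subset D_t$ be concentric cubes of blocks, with $t\le\ell^{1+3\alpha}$. Assume $t-s\ge\ell^{1+\alpha/2}$ if $k\ge1$, and $t-s\ge10\ell$ if $k=0$. For every system containing $D_t$, every $\psi$ and every $e\in\Sp$, there is a field $\tilde\psi$, equal to $me$ on $D_s$ and to $\psi$ off $D_t$, such that $|\tilde\psi-me|\le C|\psi-me|$ and
\begin{equation}\label{eq:cacc}
W_k(\psi)-W_k(\tilde\psi)\ge c_0\cE_k(\psi;D_s)-CX-\ell^{9/10},
\end{equation}
where
\[
X=\cE_k(\psi;D_t)-\cE_k(\psi;D_s)+(t-s)^{-2}\int_{D_t\setminus D_s}|\psi-me|^2 .
\]
\end{proposition}

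\begin{proof}
For $|p|\le1/4$, let $\Pi_pu$ be the point where the ray from $p$ through $u$ meets $m\Sp$. Then
\[
|\Pi_pu-u|\le C\dist(u,m\Sp),\qquad |\Pi_pu-\Pi_pu'|\le C|u-u'|/|u-p| .
\]
Since $n\ge3$, the average of $|u-p|^{-2}$ over $p$ is bounded uniformly in $u$. For a cutoff $\chi$, set
\[
\psi[\chi]=\Pi_p\big(\chi\psi+(1-\chi)me\big)+\chi(\psi-\Pi_p\psi).
\]
This equals $\psi$ where $\chi=1$, and $me$ where $\chi=0$.

Divide $D_t\setminus D_s$ into three concentric shells of comparable width. Let $\chi_1$ rise from $0$ to $1$ in the inner shell, and let $\chi_2$ fall from $1$ to $0$ in the outer shell. By averaging, we can choose $p$ with $\cE_k(\psi[\chi_1\chi_2])\le CX$. Let $\tilde\psi=\psi[\chi_1]$, and place $\psi[\chi_2]$ and $\psi[\chi_1\chi_2]$ on a torus of side $O(\ell^{1+3\alpha})$.

All four fields equal $\psi$ in the middle shell. If $k\ge1$, choose the boundary $\Sigma$ of a cube, with $\Sigma^{+2\rho}$ in this shell, such that $\cE_k(\psi;\Sigma^{+2\rho})\le C\rho X/(t-s)$. The modification in Lemma~\ref{lem:collar} then costs at most $C\delta^{-12}\ell^{-\alpha/2}X\le X$. Hence Lemma~\ref{lem:screen}(iii) gives
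\[
W_k(\psi)-W_k(\tilde\psi)\ge V_k(\psi[\chi_2])-V_k(\psi[\chi_1\chi_2])-4X-1 .
\]
For $k=0$ this holds without the last two terms, because $W_0$ is local. Now apply \eqref{eq:L}, noting that $N_k\le C\ell^{9\alpha}$.
\end{proof}

\subsection{Concentration of the fluctuation integral}

Suppose that a $(k+1)$-field satisfies
\begin{equation}\label{eq:coldplus}
|\psi-me|\le2\delta_+
\end{equation}
near a $k$-block $y$. Let $\bar y$ be the $(k+1)$-block containing $y$, and define the background field
\begin{equation}
\phi_y^*=\Gamma_j\big(m\hat\psi1_{\bar y^{+r}}\big)(y)+\vartheta\,(\psi-m\hat\psi)(\bar y),\qquad \vartheta=\frac a{a+M^3a_{jk}},
\end{equation}
with $\vartheta=0$ if $k=0$. This formula does not involve $e$. By Lemma~\ref{lem:lin} and \eqref{eq:hier}, $|\phi_y^*-me|\le\delta/100$. Up to $O(K\delta^2)$, the components of $\phi^*$ are $\Gamma_j\psi^\perp$ and $m+\vartheta(\psi^\parallel-m)$, where $\psi^\perp$ is set to zero off the region in which \eqref{eq:coldplus} is assumed. Put $\theta_0=\delta^{1+\alpha}$.

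\begin{proposition}\label{prop:conc}
There is $K_1=\ell^{C\gamma}$ with the following property. Consider a $(k+1)$-system that contains $y^{+4r}$ and satisfies \eqref{eq:coldplus} there. Adjoin the $k$-field $\phi$, and condition on its values on any set $Y$ of blocks. Suppose that $|\phi-\phi^*|\le\theta$ on $Y\cap y^{+2r}$, where $\theta_0\le\theta\le\delta^{1+\alpha/2}$. Then $|\phi_y-\phi_y^*|\le K_1\theta$ with probability at least $1-e^{-\sqrt\ell}$.
\end{proposition}

\begin{proof}
We may assume $y\notin Y$. Adjoin also the $j$-field $\xi$, and condition on $(\xi,\phi)$ off $\bar y^{+r}$. The remaining variables have density proportional to $e^{-S}$, where
\[
S=W_j(\xi)+\frac{a_{jk}}2\|\phi-Q_k\xi\|^2+\frac a2\|\psi-Q_+\phi\|^2 .
\]
If $k=0$, then $\xi=\phi$ and the middle term is absent. Let $\chi(v)=|v|^2/(1+|v|^2)$, and let $(\xi,\phi)$ minimise $S-\ell^{3/4}\chi(\phi_y-\phi_y^*)$. It suffices to prove that this minimiser has
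\begin{equation}\label{eq:goal}
|\phi_y-\phi_y^*|\le K\theta .
\end{equation}
Indeed, $S-\min S\ge\ell^{3/4}(\chi(\phi_y-\phi_y^*)-K^2\theta^2)$ then holds for all configurations, and \eqref{eq:nearmin} applies. Below we use that $|m_j-m|\le C\ell_j^{-1/2}\le\delta^2$.

\medskip\noindent\textbf{Bound on the energy.}
Let $B_p=\bar y^{+pL}$, and define
\[
\cF_p=\cE_j(\xi;B_p)+\ell\|\phi-Q_k\xi\|^2+L\|\psi-Q_+\phi\|^2 ,
\]
with the norms taken over $B_p$. The Poincar\'e inequality on $(k+1)$-blocks gives
\begin{equation}\label{eq:poinc}
L^{-2}\int_{B_{p+1}\setminus B_p}|\xi-m_je|^2\le C(\cF_{p+1}-\cF_p)+K\ell\delta^2 .
\end{equation}
Let $\tilde\xi$ be given by Proposition~\ref{prop:cacc} at level $j$ for $B_p\subset B_{p+1}$. Set $\tilde\phi=Q_k\tilde\xi$ on $B_{p+1}\setminus Y$, and $\tilde\phi=\phi$ elsewhere.

The two quadratic terms of $S(\tilde\xi,\tilde\phi)$ in $B_{p+1}$ are bounded by the right-hand side of \eqref{eq:poinc}. For the last term, this follows from \eqref{eq:poinc} and $|\tilde\xi-m_je|\le C|\xi-m_je|$. The middle term vanishes off $Y$. On a block of $Y$, we use the Poincar\'e inequality in that block together with $|\phi-me|\le\delta$. Minimality and \eqref{eq:cacc} now give
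\[
\cF_p\le C(\cF_{p+1}-\cF_p)+K\ell\delta^2 .
\]
Add $C\cF_p$ to both sides and iterate. The minimiser is bounded by $\ell^C$, so we obtain
\begin{equation}\label{eq:energy}
\cF_p\le K\ell\delta^2\qquad\text{for }p=\lfloor r/2L\rfloor .
\end{equation}
On every $k$-block of this cube $B_p$, it follows that
\begin{equation}\label{eq:avg}
|\phi-me|\le K\delta,\qquad Q_k|\xi-me|^2\le K\delta^2,\qquad Q_k|\varrho|\le K\theta_0 ,
\end{equation}
where $\varrho=|\xi|-m_j$. For the last bound, $\varrho=0$ if $j=0$, and otherwise $Q_k|\varrho|\le K\delta\ell_j/\ell$.

\medskip\noindent\textbf{Linearisation.}
Let $\omega=m_j\hat\xi$, and let $f_x$ be the derivative in $\xi_x$ of all the terms other than $W_j$. In $B_{p-1}$ we have $|f_x|\le K\ell\delta(\ell_j/\ell)^3$. We claim that at each free $j$-block $x$ there, up to a negligible error,
\begin{equation}\label{eq:res}
|(\cH_j\omega+f)_x^\perp|\le C|f_x||\omega_x^\perp|+K\ell_js_x^2/\delta_j ,
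\end{equation}
and that the factor $1/\delta_j$ can be omitted if $j=0$.

If $s_x\le\delta_j$, the Euler--Lagrange equation and \eqref{eq:expand} give
\[
(\cH_j\omega+f)_x+\lambda_x\hat\xi_x=O(K\ell_j\Theta_js_x^2).
\]
Since $\cH_j1=0$, we have $\hat\xi_x\cdot(\cH_j\omega)_x=O(K\ell_js_x^2)$. Thus $|\lambda_x|\le|f_x|+K\ell_j\Theta_js_x^2$, which proves \eqref{eq:res}. For $j=0$, the Euler--Lagrange equation holds with no error at every free $x$, and the same argument applies. If $j\ge1$ and $s_x>\delta_j$, both $|(\cH_j\omega)_x|$ and $|f_x|$ are at most $K\ell_js_x$, which again proves \eqref{eq:res}.

For $j\ge1$ we have $\delta^2/\delta_j\le\theta_0$. By \eqref{eq:energy} and \eqref{eq:avg}, the sum of \eqref{eq:res} over $x$ is therefore at most $K\ell\theta_0$. The equations for $\phi$ are linear, apart from a force $O(\ell^{3/4})$ at $y$. Replacing $Q_k\xi$ by $Q_k\omega$ in all the equations costs $K\ell\theta_0$ in total. Hence, in $B_{p-1}$ and off $Y$, the pair $(\omega^\perp,\phi^\perp)$ solves the Euler--Lagrange equations of $q_j(\cdot,\cdot;\psi^\perp)$ with an error of $\ell^1$-norm at most $K\ell\theta_0$.

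Subtract the minimiser of $q_j$, and test with the Green's function of Lemma~\ref{lem:lin}(iii), which vanishes on $Y$, truncated to $B_{p-1}$. The truncation has a negligible effect, and the boundary terms on $Y$ are at most $K\theta$. This proves the transverse part of \eqref{eq:goal}.

Finally, \eqref{eq:avg} gives $(Q_k\xi)^\parallel=m+O(K\theta_0)$. This is the longitudinal part of \eqref{eq:goal} if $k=0$. If $k\ge1$, the equations on $\bar y\setminus Y$ read
\[
a_{jk}(\phi^\parallel-m)=aM^{-3}(\psi-Q_+\phi)^\parallel+O(K\ell\theta_0).
\]
Without the error, they are solved by $m+\vartheta(\psi^\parallel-m)$. Their matrix is at least $\ell$, so \eqref{eq:goal} follows.
\end{proof}

\section{RG estimates--Part I, mixing}\label{sec:I}

\begin{lemma}\label{lem:TV}
Let $X$ be a set of $k$-blocks of diameter at most $Cr$. Consider two conditioned systems as in Proposition~\ref{prop:conc}, both containing $X^{+10r}$. Suppose that on $X^{+10r}$ they have the same field, satisfying \eqref{eq:coldplus}, the same set $Y$, and the same values of $\phi$ on $Y$, which lie within $\delta^{1+\alpha/2}$ of $\phi^*$. Then the total variation distance between the two laws of $\phi|_X$ is negligible.
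\end{lemma}

\begin{proof}
By Proposition~\ref{prop:conc}, we may condition both measures on $|\phi-me|\le\delta/10$ in $X^{+2r}$. Condition also on $\phi$ off $T=X^{+r}\setminus Y$. We obtain two measures on the same product of balls, using transverse coordinates if $k=0$.

By Lemma~\ref{lem:screen}(i), the gradients of their potentials equal, up to negligible errors, one function of $\phi$ with range at most $2L$. By (S), the Jacobian of this function is
\begin{equation}\label{eq:A}
\cA+O(K\ell\Theta\delta),\qquad \cA=(\cH\oplus\cM)+aQ_+^*Q_+ .
\end{equation}
Lemma~\ref{lem:lin}(i) holds for $\cA$ as well, since $\cM\ge\ell/2$.

Run the two stationary Langevin diffusions, with normal reflection \cite{Tan} and the same Brownian motion. Let $v$ be their difference, and let $f=-\dist(\cdot,X)/L^{1+b/4}$. By convexity of each ball, the reflections do not increase $\|e^fv\|$. Therefore
\[
\frac d{dt}\|e^fv\|^2\le-\frac\ell K\|e^fv\|^2+\text{negligible},
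\]
because the conditioned values differ only where $e^f$ is negligible. Letting $t\to\infty$ gives a coupling in which $v$ is negligible on $X^{+2L}$.

Under this coupling, consider the two conditional laws of $\phi|_X$ given the other blocks. The gradients of their log-densities differ negligibly on a bounded convex set, so their total variation distance is negligible. Averaging proves the lemma.
\end{proof}

\begin{proposition}\label{prop:M}
Property (M) holds at level $k+1$, with coldness at $z$ understood as \eqref{eq:coldplus} on $z^{+2w_+}$.
\end{proposition}

\begin{proof}
On each coordinate axis, mark multiples of $L$ with spacings in $[200r,400r]$, and colour the marks $1,2,3,4$ cyclically. The coordinate planes through the marks of colour $i$ divide space into boxes of colour $i$. A \emph{round} consists of the following operations, none of which moves the spins adjacent to $\partial D$.
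\begin{enumerate}
\item Sample $\phi$ given $\sigma$.
\item For $i=1,2,3,4$, perform a heat-bath update in each box of colour $i$. It jointly resamples $\phi$ at distance more than $15r$, and $\sigma$ at distance more than $5r$, from the boundary of the box. If $k=0$, only the first set of variables is resampled.
\item Apply the level-$k$ kernel $P_\phi$, and forget $\phi$.
\end{enumerate}
A round preserves every system with field $\psi$. We couple two rounds so that an update gives equal results whenever its two conditional laws coincide, and use the level-$k$ coupling in the last operation. Disagreement then spreads by at most $Cr$ in one round.

It remains to specify the coupling in the second operation. Call a $k$-block \emph{settled} after stage $i$ if $\phi=\phi'$ and $|\phi-\phi^*|\le K_1^i\theta_0$ on it. Consider a box of colour $i$ in $D$ on which $\psi=\psi'$ satisfies \eqref{eq:coldplus}. Let $X$ be the set of its updated blocks $y$ such that all non-updated blocks in $y^{+10r}$ were settled after stage $i-1$. Couple the laws of $\phi|_X$ maximally. By Proposition~\ref{prop:conc} and Lemma~\ref{lem:TV}, all of $X$ is settled after stage $i$, except with negligible probability.

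Now suppose that $\psi=\psi'$ is cold at $z$. Outside an event of negligible probability, the following holds in $z^{+3w_+/2}$. A block that is unsettled after stage $i$ is within $10r$ of a block that was unsettled after stage $i-1$ and that lies within $15r$ of a plane of colour $i$. So a block of $z^{+w_++r}$ that is unsettled after stage $4$ is within $60r$ of planes of all four colours. Two of these planes are parallel, which is impossible.

Thus $\phi=\phi'$ is cold throughout $z^{+w_+}$, and the last operation makes the spins agree there. This happens with probability at least $2/3$, whatever the inputs. Let $P_\psi$ consist of $\lceil L^{b/4}\rceil$ rounds. Its range is at most $CL^{b/4}r\le w_+/2$, which proves (a). After one successful round, agreement on $z$ persists to the end, which proves (b).
\end{proof}

\section{RG estimates--Part II, small fields}\label{sec:II}

\begin{proposition}\label{prop:S}
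There is $m_+$ with $|m_+-m|\le\ell^{-1/2}$ for which (S) holds at level $k+1$.
\end{proposition}

\begin{proof}
Fix a $(k+1)$-block $z$ and $e\in\Sp$. Let $\psi=me+x$, where $x$ is supported on $z^{+2w_+}$ and $\|x\|_\infty\le2\delta_+$. In the free system on $z^{+10w_+}$, freeze $\phi=me$ off $z^{+5w_+}$, and put
\[
S=W_k(\phi)+\frac a2\|\psi-Q_+\phi\|^2,\qquad f(x)=-\log\int e^{-S}d\phi .
\]
Up to a constant, $f$ is the effective potential of a $(k+1)$-system on $z^{+2w_+}$. By Proposition~\ref{prop:M}, the new force $G_z^+$ differs negligibly from $\partial_zf$. We omit negligible terms for the rest of the proof.

\medskip\noindent\textbf{Change of variables.}
Define $(x,\cH^\#x)=\min q_k(\cdot\,;x)$ and
\[
\cM^\#=(a^{-1}+Q_+\cM^{-1}Q_+^*)^{-1},\qquad \Gamma^\parallel=\cM^{-1}Q_+^*\cM^\# ,
\]
with $\cM^{-1}=0$ if $k=0$. By Neumann series, these kernels decay exponentially on scale $L$, and both $\Gamma^\parallel$ and $\cM^\#/L-1$ have norm $O(M^{-2})$ on $\ell^\infty$. On the free blocks, write
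\begin{equation}
\phi=\bar\phi(x)+\zeta,\qquad \bar\phi=\big(m+\Gamma^\parallel(|\psi|-m)\big)\,\Gamma_k\hat\psi\,/\,|\Gamma_k\hat\psi| .
\end{equation}
If $k=0$, we use this relation for the transverse components, and include the Jacobian of the chart in $S$. The derivative of $\bar\phi$ at $x=0$ is the minimiser of the linearised problem. Hence
\begin{equation}\label{eq:U}
S=\mathrm{const}+\tfrac12\big(x,(\cH^\#\oplus\cM^\#)x\big)+\tfrac12(\zeta,\cA\zeta)+U(\zeta,x),
\end{equation}
with $\cA$ as in \eqref{eq:A}. By (S) and Taylor's formula, $\|D^pU\|\le K\ell\Theta\delta^{3-p}$ for $p\le3$ and $\|\zeta\|_\infty\le\delta/5$.

\medskip\noindent\textbf{The third derivative.}
Rotation invariance gives the better bound
\begin{equation}\label{eq:third}
\|\partial_x^3U\|\le\ell^{Cb}L\Theta .
\end{equation}
To prove it, fix $\zeta$ and move $x$ along a line $x+t\dot x$, with $\|\dot x\|_\infty\le1$. All bounds in this paragraph hold together with the $t$-derivatives that are needed. By Lemma~\ref{lem:lin}(ii) and $\delta\le M^{-2}$,
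\[
|\phi|\le\ell^{Cb},\qquad |\nabla\phi|\le\ell^{Cb}M^{-1},\qquad |\varrho|\le\ell^{Cb}M^{-2}.
\]
There are at most $\ell^{Cb}M^3$ blocks, and
\[
\frac d{dt}W_k=\frac12\frac d{dt}(\phi,\cH\phi)+\sum_y(G-\cH\phi)_y\cdot\dot\phi_y .
\]
Since $(\phi,\cH\phi)=-\frac12\sum\cH(y,y')|\phi_y-\phi_{y'}|^2$, the first term and its first two derivatives are at most $\ell^{Cb}L$. For the second term, let $T(t)$ be the minimal rotation taking $\hat\phi_y$ to $e$, and put $u=T\phi-me$. On $y^{+2w}$, we have $|u|\le\ell^{Cb}M^{-1}$ and $|u^\parallel|\le\ell^{Cb}M^{-2}$. By equivariance,
\[
T(G-\cH\phi)_y=\big((\cM-\cH)u^\parallel\big)_ye+E(u),
\]
where $E$ vanishes to second order at $0$ and $\|D^2E\|\le\ell\Theta$. So each summand and its first two derivatives are at most $\ell^{1+Cb}\Theta M^{-2}$. (For $k=0$ the summands vanish.) The other term of $S$ contributes at most $\ell^{Cb}L$. Summing and polarising proves \eqref{eq:third}.

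\medskip\noindent\textbf{Integration.}
By Proposition~\ref{prop:conc}, the integral defining $f$ may be restricted to $\|\phi-me\|_\infty\le\delta/10$. On this convex set, the Hessian of $S$ is at least $\ell/K$, and the minimiser has $\|\zeta\|\le K\Theta\delta^2$. The measure is therefore concentrated on $\|\zeta\|\le\delta/40$.

Take a smooth cutoff $\chi(\zeta)$ equal to one on this ball and zero for $\|\zeta\|\ge\delta/20$. Replace $U$ by $\chi U+(1-\chi)U(0,x)$, and integrate over all $\zeta$. This changes $f$ negligibly and preserves the bounds on $U$. Lemma~\ref{lem:laplace} then gives
\[
\|D^2f-\cH^\#\oplus\cM^\#\|\le K\ell\Theta\delta,\qquad \|D^3f\|\le\ell^{Cb}L\Theta\le\tfrac12L\Theta_+ .
\]
Also $\|Df(0)\|=\|\langle\partial_xU\rangle\|\le K\Theta\delta\sqrt\ell$, because $\|\zeta\|$ has mean at most $K/\sqrt\ell$ at $x=0$.

It follows that $g(t)=e\cdot G_z^+(te)$ satisfies
\begin{equation}\label{eq:radial}
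g'(t)\ge L/2\qquad\text{for }|t-m|\le2\delta_+ ,
\end{equation}
and has a zero $m_+$ within $\ell^{-1/2}$ of $m$. By symmetry, $G_z^+(m_+e)=0$. The bounds on $D^2G^+_z$ and $\cM_+$ are now proved.

Both $\cH_+$ and $\cH^\#$ are even and annihilate constants, so their Fourier symbols differ by at most $K\ell\Theta\delta|p|^2$. The map $\cH\mapsto\cH^\#$ is monotone, does not increase a ratio of forms, and takes $\cH_k^0$ to $\cH_+^0$. Since $K\Theta\delta\ll\delta^{1/2}$, the bound on $\cH_+$ follows.
\end{proof}

As $|m_+-m|\le\delta_+$, Proposition~\ref{prop:M} gives (M) at level $k+1$. The same computation controls local observables.

\begin{corollary}\label{cor:obs}
Let $O$ be a function of the spins in a $k$-block $z$, with $|O|\le1$ and $k\ge1$. Let $O_k(\psi)$ be its expectation in the free $k$-system on $z^{+2w}$, and let $\lambda_k$ be the supremum of $\|DO_k\|$ over fields that are cold at $z$. Define $\lambda_{k+1}$ in the same way, using $\bar z$. Then $\lambda_{k+1}\le\ell^{Cb}(\lambda_k+1)$.
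\end{corollary}

\begin{proof}
By Lemma~\ref{lem:screen}(i), $O_{k+1}(\psi)=\langle O_k(\bar\phi(x)+\zeta)\rangle$ in the measure of the previous proof, up to a negligible error. After inserting the cutoff $\chi$, the integrand has $x$-derivative at most $\ell^{Cb}\lambda_k$ and $\zeta$-derivative at most $K\lambda_k$. Apply the last assertion of Lemma~\ref{lem:laplace}.
\end{proof}

\section{RG estimates--Part III, large fields}\label{sec:III}

We prove (L) at level $k+1$, which completes the proof of Theorem~\ref{thm:RG}. The constants $c_0$ and $C_0$ must not deteriorate in this step.

\subsection{Lower bound}

We use two consequences of reflection positivity on even tori. Gaussian domination \cite{FSS} states that $\langle e^{(h,\nabla\sigma)}\rangle\le e^{\|h\|^2/2\ell_0}$ for every function $h$ of the bonds. The chessboard estimate \cite{FILS} states that, for bounded $f_y\ge0$,
\[
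\Big\langle\prod_yf_y(Q_i\sigma(y))\Big\rangle\le\prod_y\Big\langle\prod_{y'}f_y(Q_i\sigma(y'))\Big\rangle^{1/N_i}.
\]

By \eqref{eq:CS} and duality, $\langle e^{(h,\nabla Q_i\sigma)}\rangle\le e^{\|h\|^2/2\ell_i}$. In \eqref{eq:W}, use the inequality
\[
-\frac{\ell_i}2\|v\|^2\le\frac{\|\nabla^*h\|^2}{2\ell_i}-(h,\nabla v)
\]
with $v=\psi-Q_i\sigma$ and $h=\ell_i\nabla\psi/13$. At every level this gives
\begin{equation}\label{eq:GD}
V_i(\psi)\ge\frac{\ell_i}{26}\|\nabla\psi\|^2-CN_i\log\ell_i .
\end{equation}

Let $v(t)=V_+(te)/N_+$ for $t\ge0$. Insert the average of \eqref{eq:GD} and \eqref{eq:L} at level $k$ into \eqref{eq:RG}, and use
\[
|t-m|\le|te-Q_+\phi|+Q_+|\phi-Q_+\phi|+Q_+|\varrho|
\]
together with the Poincar\'e inequality. We obtain
\begin{equation}\label{eq:weak}
v(t)\ge cL(t-m)^2-K\sqrt\ell .
\end{equation}
Here $c$ does not depend on $c_0$, because $L\sum Q_+\varrho^2=M^{-2}\ell\|\varrho\|^2$.

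For $|t-m_+|\ge\delta_+$, the first term in \eqref{eq:weak} absorbs the error. For $|t-m_+|\le\delta_+$, Lemma~\ref{lem:screen}(i) and \eqref{eq:radial} give $v(t)\ge v(m_+)+\frac L4(t-m_+)^2$, up to a negligible error. Moreover $v(m_+)\ge-C\log L$, by \eqref{eq:GD}. Thus, for all $t$,
\[
v(t)\ge cL(t-m_+)^2-C\log L .
\]
The chessboard estimate says that $V_+(\psi)\ge\sum_yv(|\psi_y|)$. Averaging this with \eqref{eq:GD} proves the lower bound in \eqref{eq:L}, with $c_0$ depending only on $n$.

The chessboard estimate also gives $\int_{\R^n}e^{-v(|x|)}dx\ge1$. The region $||x|-m_+|\ge\delta_+$ contributes negligibly, and its complement has volume at most $1/2$. Hence $v(m_+)\le1$.

\subsection{Upper bound}\label{sec:upper}

Let $\psi$ be a $(k+1)$-field. Assign the value $m_j\hat\psi_y$ to the lowest corner of each block $y$, and let $o_y$ be the diameter of the eight corner values of $y$. Then $L\sum o_y^2\le C\cE_+(\psi)$.

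We extend these values to a map $u$ into $m_j\Sp$. On edges we use geodesics. The loop around a face has bounded length, so it misses a spherical cap of radius $c$, as $n\ge3$. Using stereographic projection, we fill the face with Lipschitz constant $Co_y/L$. Inside $y$, we take $u$ constant along the rays from the centre $x_y$. Thus the gradient of $u$ is at most $Co_y/|x-x_y|$.

If $j=0$, let $\xi$ be $u$ sampled at the centres of $j$-blocks, with any value from $u(\partial y)$ assigned to $x_y$. If $j\ge1$, put $\rho=\ell_j\delta_j^{-2}$. Choose coordinate planes of the $j$-grid, with spacings in $[\rho,4\rho]$ and at distance at least $\rho/2$ from all the centres $x_y$. Before sampling, compose $u$ with a $2$-Lipschitz map of each coordinate which collapses the $6w_j$-neighbourhood of each plane onto that plane, and moves points by at most $6w_j$. In both cases,
\begin{equation}\label{eq:trial}
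\cE_j(\xi)+L\|\psi-Q_+\xi\|^2\le C\cE_+(\psi)+L^{1/4}N_+ .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
V_j(\xi)-V_j(m_je)\le CL\sum_yo_y^2+N_j .
\end{equation}
Given this, restrict \eqref{eq:RG}, from level $j$ to level $k+1$, to fields within $L^{-2}$ of $\xi$. Since $V_j(m_je)\le N_j\le L^{4\alpha}N_+$, the bounds \eqref{eq:trial} and \eqref{eq:claim} prove the upper bound in \eqref{eq:L}, with $C_0$ depending only on $n$.

For $j=0$, \eqref{eq:claim} is immediate. Let $j\ge1$. The field $\xi$ is cold near the chosen planes. Apply Lemma~\ref{lem:screen}(iii) to the slab of half-width $3w_j$ around one plane. It shows that deleting the bonds across the plane changes $W_j$ by an amount that depends only on $\xi$ within $6w_j$ of the plane, up to a negligible error per block.

Cut the torus in this way into slabs in the first direction. Glue each slab to its mirror image to form a new torus. Since $\xi$ is constant in the normal direction near each plane, gluing costs the opposite of cutting. So $W_j$ of the original torus is half the sum of $W_j$ over the new tori. Repeating this in the other two directions, and also for the constant field, gives
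\begin{equation}\label{eq:boxes}
V_j(\xi)-V_j(m_je)=\frac18\sum_B\big(W_j(\xi^B)-W_j(m_je)\big)+N_j\times\text{negligible}.
\end{equation}
Here $B$ runs over the boxes between the planes, and each term is evaluated on the torus formed by eight reflected copies of $B$, with reflected field $\xi^B$.

Suppose that the oscillation of $\xi$ on $B$ is at most $\delta_j/2$. Rotate $e$ so that $m_je$ is a value of $\xi^B$, and join $m_je$ to $\xi^B$ by the linear path projected onto $m_j\Sp$. Integrating \eqref{eq:expand} along this path bounds the term of $B$ by
\[
\tfrac12(\xi^B,\cH_j\xi^B)+K\Theta_j\delta_j\cE_j(\xi^B)\le C\cE_j(\xi;B),
\]
up to a negligible error.

Any other box lies within $C\rho/\delta_j$ of a centre $x_y$ with $o_y\ge c\delta_j$. By \eqref{eq:force}, the boxes near such a centre contribute at most $C\ell_j\delta_j^{-9}\le Lo_y^2$ in total. This proves \eqref{eq:claim}, and Theorem~\ref{thm:RG}. \qed

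\section{Proof of the main theorem}\label{sec:main}

\subsection{Defects are sparse}

We use Gehring's lemma, in the form due to Giaquinta and Modica \cite{GM}; see also \cite[Chapter~V]{Gia}. There is an absolute constant $\eta>0$ with the following property. Suppose that $g\ge0$ is square integrable on a cube $B_0\subset\R^3$, and that
\begin{equation}\label{eq:RH}
\fint_Bg^2\le A\Big(\fint_{4B}g^{6/5}\Big)^{5/3}+\eta\fint_{4B}g^2
\end{equation}
for all cubes $B$ with $4B\subset B_0$. Then, for some $\epsilon,A'>0$ depending only on $A$,
\begin{equation}\label{eq:Geh}
\Big(\fint_{B_0/2}g^{2+2\epsilon}\Big)^{1/(1+\epsilon)}\le A'\fint_{B_0}g^2 .
\end{equation}

\begin{proposition}\label{prop:sparse}
Let $k\ge1$ and $R=\ell\lceil\ell^\alpha\rceil^2$. Let $\sigma$ have the law of the $O(n)$ model in a region containing $D_{20R}$, with any boundary condition or mixture of boundary conditions. On $D_{20R}$, let $\psi$ be $Q_k\sigma$ plus independent Gaussian noise of variance $1/\ell$ per component. With probability at least $1-e^{-\sqrt\ell}$, fewer than $R/\ell$ blocks $z\subset D_{2R}$ have $s_z>\delta$.
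\end{proposition}

\begin{proof}
The density of $\psi$ is proportional to $e^{-W_k}$ for a system on $D_{20R}$. By \eqref{eq:nearmin}, we may assume $W_k(\psi)\le\min W_k+\ell^{3/5}$. Then $|\psi|\le3$, by \eqref{eq:force}.

Let $r_1=\ell\lceil\ell^\alpha\rceil$. Consider a cube of blocks $D$ with half-side $t\ge r_1$ and $2D\subset D_{20R}$. Apply Proposition~\ref{prop:cacc} successively to $p\le\log^2\ell$ shells of comparable width between $D$ and $2D$. Filling the hole each time gives, for every $e\in\Sp$,
\begin{equation}\label{eq:iter}
\cE_k(\psi;D)\le(1-c)^p\cE_k(\psi;2D)+\frac{Cp^2}{t^2}\int_{2D}|\psi-me|^2+C\ell^{9/10}.
\end{equation}
With $D=D_{10R}$ and the largest $p$, we obtain $\cE_k(\psi;D_{10R})\le R\log^5\ell$.

Let $g_0^2=\ell^{-2}(|\nabla\psi|^2+\varrho^2)$ be the energy density. Take $e$ in the direction of the mean of $\psi$ on $2D$. The Sobolev--Poincar\'e inequality gives
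\[
t^{-2}\fint_{2D}|\psi-me|^2\le C\Big(\fint_{2D}g_0^{6/5}\Big)^{5/3}.
\]
Partition space into cells of side $r_1$, and let $g^2$ be $R^{-2}$ plus the cell average of $g_0^2$. We check \eqref{eq:RH} for $g$ on $D_{10R}$.

For cubes of half-side at least $10r_1$, enlarge the cube to a union of cells, and use \eqref{eq:iter} with a fixed large $p$. By Jensen's inequality we may replace $g_0$ by $g$. The additive error is absorbed because $\ell^{9/10}/r_1^3\le R^{-2}$. For smaller cubes, \eqref{eq:RH} holds because $g$ is constant on cells, and every cell meeting $B$ occupies a fixed fraction of $4B$.

The constant $A$, and hence $\epsilon$, depends only on $n$. We may therefore have chosen $\kappa\le\alpha\epsilon/100$.

If $s_z>\delta$, some block in $z^{+2w}$ carries energy at least $\ell\delta^3$. On its cell, $g^2\ge\ell\delta^3/r_1^3\ge\ell^{\alpha/2}R^{-2}$. By \eqref{eq:Geh}, all such cells in $D_{5R}$ carry energy at most $\ell^{-\alpha\epsilon/2}R\log^C\ell$ in total. So the number of blocks $z\subset D_{2R}$ with $s_z>\delta$ is at most $\delta^{-4}\ell^{-\alpha\epsilon/2}R/\ell<R/\ell$.
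\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $N$ be large, and take the largest $k$ with $21R\le N\ell_0$. Then $\ell\ge N^{9/10}$, and $D_R$ contains the sites with $|x|\le N^{9/10}$. Let $\sigma'$ be the translate of $\sigma$ by $v$. Proposition~\ref{prop:sparse} applies to both configurations.

Deterministically, $|Q_k\sigma-Q_k\sigma'|\le2\ell_0/\ell$. There are $O(\ell^{6\alpha})$ blocks, and the noise has variance $1/\ell$. Hence the laws of the two noisy fields are within total variation distance $C\ell_0\ell^{-1/2+3\alpha}$. Couple these fields maximally.

When they agree, the two conditional laws of the spins are $k$-systems with the same field. By Proposition~\ref{prop:sparse}, except with negligible probability, one of the $R/\ell$ disjoint layers $D_{t+\ell}\setminus D_t$, $R\le t<2R$, consists of cold blocks. This layer is determined by the field. By Lemma~\ref{lem:screen}(i), the spins can be coupled to agree on it, except with negligible probability.

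Given the spins on the layer, the two laws in $D_t$ are identical. So the spins can be coupled to agree on $D_R$, with total failure probability at most $C_{n,\beta}N^{-2/5}$. Averaging over $\tau$ and letting $N\to\infty$ shows that every Gibbs measure is translation invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $z_k=[0,\ell_k)^3$, and let $\nu_{k,e}$ be the free $k$-system on $z_k^{+2w_k}$ with constant field $m_ke$. These measures are rotations of one another as $e$ varies. Along a subsequence, they converge weakly to measures $\mu_e$, uniformly in $e$. Changing a fixed finite set of spins changes the block term in \eqref{eq:W} by $o(1)$ as $k\to\infty$. Hence $\mu_e\in\cG_\beta$.

Let $\mu\in\cG_\beta$, and let $\psi$ be its noisy $k$-field. By (i), the probability that $s_z>\delta_k$ is the same for all $z\subset D_{2R}$. By Proposition~\ref{prop:sparse}, it tends to zero.

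Let $O$ be a continuous local function supported in the positive octant. Corollary~\ref{cor:obs} and \eqref{eq:hier} give $\lambda_k\delta_k\to0$. Together with Lemma~\ref{lem:screen}(i), this shows that
\[
\mu(O)=\int\nu_{k,e}(O)\,\mathbb P(\hat\psi_{z_k}\in de)+o(1).
\]
Along a further subsequence, the law of $\hat\psi_{z_k}$ converges to some $\lambda$. Then $\mu$ and $\int\mu_e\,\lambda(de)$ agree on the positive octant. Both are translation invariant, so they are equal.

The compact convex set $\cG_\beta$ has an extreme point, which must be one of the $\mu_e$. By symmetry, all the $\mu_e$ are extremal, and hence ergodic. Symmetry also gives $\mu_e(\sigma_0)=m_*e$. If $m_*=0$, the empirical magnetisation would tend to zero in every Gibbs measure. This contradicts the long-range order of the periodic states at large $\beta$ \cite{FSS}. Replacing $e$ by $-e$ if necessary, we have $m_*>0$.
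\end{proof}

\appendix

\section{Linear estimates}\label{app:lin}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
By (S) and the Poincar\'e inequality on $(k+1)$-blocks,
\begin{equation}\label{eq:coerc}
q_i(u,v;0)\ge c\ell_i\|\nabla u\|^2+cL^{-2}\int(u^2+v^2).
\end{equation}
This gives $\cA_k\ge\ell/K$.

Write $(u,\cH_iu')=-\frac12\sum\cH_i(y,y')(u_y-u_{y'})(u'_y-u'_{y'})$, and note that $\sum_{y'}|\cH_i(y,y')|\le\ell_i\ell^{Cb}$. Conjugation by $e^f$ changes the first term of $q_i$ by at most $\ell^{Cb}L^{-2-b/2}\int u^2$ in this crude bound, so we use the following sharper computation. By symmetry, the change equals
\[
\sum_{y,y'}\cH_i(y,y')\big(\cosh(f_y-f_{y'})-1\big)u_yu_{y'} .
\]
Replacing $u_yu_{y'}$ by $u_y^2$, and $\cosh t-1$ by $t^2/2$, costs at most $\ell^{Cb}M^{-1}q_i(u,v;0)$. The remaining sum is $\sum_yu_y^2\,d_y$, where $d_y=\frac12\sum_{y'}\cH_i(y,y')(f_y-f_{y'})^2$.

Partition space into cubes of side about $\sqrt M\ell_i$. On one cube, extend $f$ by reflection to the doubled torus and apply $0\le\cH_i\le C\ell_i\nabla^*\nabla$. The boundary layer has relative size $\ell^{Cb}M^{-1/2}$, so the average of $d_y$ over the cube is $O(\ell_i^3L^{-2-b/2})$. By the Poincar\'e inequality, replacing $u^2$ by its averages on these cubes costs at most $\ell^{Cb}M^{-1/2}q_i(u,v;0)$. Thus the first term changes by $o(1)\,q_i(u,v;0)$.

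The oscillation of $f$ is at most $\ell L^{-1-b/4}$ on a $k$-block and $L^{-b/4}$ on a $(k+1)$-block. By \eqref{eq:coerc} and the Cauchy--Schwarz inequality, the other two terms change by at most $CL^{-b/4}q_i(u,v;0)$. This proves (i). The exponential decay follows by the Combes--Thomas argument \cite{CT}, for any Dirichlet set. Constants solve the equations for constant $x$, so $\Gamma_i1=1$.

For the sup bounds, suppose that $\cH_iu=\ell_iP^{-2}h$, where $h$ is constant on cubes of side $P\ell_i$ and $\|h\|$ is its norm as a function of these cubes. The symbol of $\cH_i$ is at least $c\ell_i|p|^2$. Therefore
\[
\|\nabla u\|_\infty\le CP\int_{[-\pi,\pi]^3}\frac{|\tilde h(Pp)|}{|p|}\prod_{l=1}^3\frac{dp_l}{1+P|p_l|}\le\frac CP\|h\| ,
\]
where $\tilde h$ is the Fourier series of $h$. For the last step, apply the Cauchy--Schwarz inequality on each period cell of $\tilde h(P\,\cdot)$, using that $|p|^{-2}$ is locally integrable.

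In (ii), the Euler--Lagrange equations have this form with $P=L/\ell_i$ and $h=(a/L)(x-Q_+v)$. Comparison with $u=v=0$ gives $\|h\|+\|Q_+v\|\le C\|x\|$. Also $v-Q_ku=O(M^{-2}\|h\|)$. Hence $\|v\|_\infty+M\|\nabla v\|_\infty\le C\|x\|$. By exponential decay, only the $\ell^{Cb}$ values of $x$ within distance $r$ matter, and (ii) follows.

In (iii), \eqref{eq:coerc} gives $\|v\|+\|Q_ku\|\le K/\ell$. If $i<k$, apply the gradient bound with $P=\ell/\ell_i$ and $h=(a_{ik}/\ell)(v-Q_ku)$.
\end{proof}

\section{Laplace integrals}

\begin{lemma}\label{lem:laplace}
Let $\zeta$ range over a Euclidean space and $x$ over a convex set, both of dimension at most $K$. Suppose that $\cA\ge\ell/K$, $\|D^2U\|\le K\ell\Theta\delta$ and $\|D^3U\|\le K\ell\Theta$. Let
\[
f_0(x)=-\log\int e^{-\frac12(\zeta,\cA\zeta)-U(\zeta,x)}d\zeta ,
\]
and let $\langle\cdot\rangle$ be the corresponding expectation. Then
\[
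\|D^2f_0\|\le K\ell\Theta\delta,\qquad \|D^3f_0\|\le\sup\|\partial_x^3U\|+K\ell\Theta^2\delta .
\]
Moreover, for any smooth function $O(\zeta,x)$,
\[
\|D\langle O\rangle\|\le\sup\|\partial_xO\|+K\Theta\delta\sup\|\partial_\zeta O\| .
\]
\end{lemma}

\begin{proof}
The exponent is uniformly concave in $\zeta$. By implicit differentiation, its maximiser $\zeta_*(x)$ satisfies $\|D\zeta_*\|\le K\Theta\delta$ and $\|D^2\zeta_*\|\le K\Theta$. The variable $v=\zeta-\zeta_*$ has density proportional to $\exp(-\frac12(v,\cA v)-\Delta)$, where
\[
\Delta=U(\zeta_*+v,x)-U(\zeta_*,x)-\partial_\zeta U(\zeta_*,x)v .
\]
By uniform convexity, $\|v\|$ has size at most $K/\sqrt\ell$ in every fixed moment. From now on, $D$ differentiates in $x$ at fixed $v$. Taylor's formula gives $\|D\Delta\|\le K\ell\Theta\|v\|^2$ and $\|D^2\Delta\|\le K\ell\Theta\|v\|$. With semicolons denoting cumulants, and mixed terms symmetrised,
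\begin{align*}
D\langle O\rangle&=\langle DO\rangle-\langle O;D\Delta\rangle,\\
D^2\langle O\rangle&=\langle D^2O\rangle-2\langle DO;D\Delta\rangle-\langle O;D^2\Delta\rangle+\langle O;D\Delta;D\Delta\rangle .
\end{align*}
The first identity proves the last assertion, since $\ell^{-1/2}\le\delta$.

For the others, take $O=\partial_xU$, so that $Df_0=\langle O\rangle$. Then $\|DO\|\le K\ell\Theta\delta$ and $D^2O=\partial_x^3U+O(K\ell\Theta^2\delta)$. Inside a cumulant we may subtract from $O$ its value at $v=0$, which leaves a quantity of size $K\ell\Theta\delta\|v\|$. Substituting these bounds proves the lemma.
\end{proof}

\end{document}
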